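\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=blue,urlcolor=cyan]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\nd}{\operatorname{nd}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\image}{\textup{i}}
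\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Vanishing theorems on covers]{Vanishing theorems on covers and the Singer conjecture for K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove vanishing theorems of Akizuki--Nakano type and of Kawamata--Viehweg--Koll\'ar--Nadel type on Galois covers of compact K\"ahler manifolds. The positivity is supplied by a cohomology class coming from the deck group, and we assume that the finite central extensions defined by this class are sofic. In particular, the conjectures of Singer and Hopf hold for an aspherical compact K\"ahler manifold as soon as the finite central extensions of its fundamental group are sofic. No curvature condition and no linear representation is needed. For a projective variety which is a $K(\pi,1)$ in the \'etale topology, we show with no further hypothesis that every perverse sheaf with rational coefficients has non-negative Euler characteristic.
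\end{abstract}

\maketitle

\section{Introduction}

The vanishing theorems of complex geometry fall into two groups. Those of Kodaira, Akizuki--Nakano, Kawamata--Viehweg, Nadel and Koll\'ar draw their strength from the curvature of a line bundle. Those of Green--Lazarsfeld and Gromov concern the trivial bundle and draw their strength from the fundamental group. The first group now has a very general numerical form, while the central problems of the second, raised by Hopf, Singer and Koll\'ar, have been solved only under restrictive assumptions. In this paper we carry the numerical form over to the second group.

We begin with some notation. For a singular Hermitian metric $h=e^{-\varphi}$ on a line bundle $L$, the multiplier ideal sheaf $\cI(h)$ consists of the holomorphic germs $f$ such that $|f|^2e^{-\varphi}$ is locally integrable. The numerical dimension $\nd(\alpha)$ of a pseudo-effective class is the largest $k$ for which the positive product $\langle\alpha^k\rangle$ is not zero. Cao \cite{Cao14} defined a numerical dimension $\nd(T)$ for closed positive $(1,1)$-currents, which is at most that of the class of $T$.

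The following theorem of Meng, Qing and Zhou is our point of departure. It contains the theorem of Cao and Guan--Zhou \cite{Cao14,GZ15} and, over a smooth base, that of Koll\'ar \cite{Kol86}.

\begin{theorem}[{\cite[Theorem 1.8]{MQZ26}}]\label{MQZ}
Let $\pi:X\to Y$ be a surjective holomorphic map of compact K\"ahler manifolds, with $\dim Y=m$. Suppose that $\image\Theta_{L,h}\geq\pi^*T$, where $(L,h)$ is a singular Hermitian line bundle on $X$ and $T$ is a closed positive $(1,1)$-current on $Y$. Then
$$H^p(Y,R^q\pi_*(K_X\otimes L\otimes\cI(h)))=0\quad\text{for } p\geq m-\nd(T)+1,\ q\geq0.$$
\end{theorem}

If $L$ is trivial, then $T=0$ and the theorem says nothing. Nevertheless a statement of the same shape is known in that case.

\begin{theorem}[\cite{GL87}]\label{GL}
Let $Y$ be a compact K\"ahler manifold of dimension $m$ whose Albanese image has dimension $k$. Then for general $P\in\operatorname{Pic}^0(Y)$,
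$$H^p(Y,K_Y\otimes P)=0\quad\text{for } p\geq m-k+1.$$
\end{theorem}

Hacon \cite{Hac04} extended this to higher direct images in the projective case. Observe that $k$ is the numerical dimension of the pull-back of a K\"ahler class on the Albanese torus, and that this class comes from the cohomology of a free abelian quotient of $\pi_1(Y)$.

For a non-abelian quotient $\Gamma$, the general flat twist is replaced by $L^2$ cohomology on the cover $\widetilde X\to X$ with group $\Gamma$. We write $\cH^k(\widetilde X)$ and $\cH^{p,q}(\widetilde X)$ for the spaces of square integrable harmonic forms. The main problem is the following; see \cite[Chapter 11]{Luc02}.

\begin{conjecture}[Singer, Hopf]\label{Singer}
Let $X$ be a closed aspherical manifold of real dimension $2n$, with universal cover $\widetilde X$. Then $\cH^k(\widetilde X)=0$ for $k\neq n$. In particular $(-1)^n\chi_{\rm top}(X)\geq0$.
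\end{conjecture}

The basic result in the K\"ahler case is due to Gromov, who treated bounded primitives, and to Cao--Xavier and Jost--Zuo.

\begin{theorem}[\cite{Gro91,CX01,JZ00}]\label{Gromov}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. If the lift of $\omega$ to $\widetilde X$ has a primitive of at most linear growth, then $\cH^k(\widetilde X)=0$ for $k\neq n$.
\end{theorem}

This covers K\"ahler manifolds of non-positive sectional curvature. More recently Deng and Wang \cite{DW24a} proved Hopf's inequality for aspherical projective manifolds with linear fundamental group. In \cite{DW24b} they proved the linear case of Koll\'ar's conjecture \cite{Kol95} that $\chi(X,K_X)\geq0$ when the fundamental group is generically large.

On an aspherical manifold the K\"ahler class always comes from the fundamental group, but its primitives may grow exponentially (Remark~\ref{rem:Kuga}). One is thus led to ask whether the growth condition in Theorem~\ref{Gromov} is needed at all, and whether Theorem~\ref{MQZ} has a counterpart for classes coming from an arbitrary group. We answer both questions under the following approximation property. Sofic groups are recalled in Section~\ref{Sec:Pre}; they include all residually finite groups and all amenable groups. By a \emph{$\Gamma$-cover} we mean a principal bundle under a countable group $\Gamma$. It need not be connected, so that it can be pulled back by any map.

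\begin{definition}\label{def:sofic class}
Let $\widetilde X\to X$ be a $\Gamma$-cover of a compact manifold. A class $c\in H^2(X,\ZZ)$ is \emph{sofic} if, for infinitely many integers $N\geq2$, its reduction modulo $N$ is the pull-back of a class $e\in H^2(\Gamma,\ZZ/N)$ whose central extension
$$1\to\ZZ/N\to\Gamma_e\to\Gamma\to1$$
is a sofic group. A class in $H^2(X,\RR)$ is \emph{sofic} if it is a real linear combination of sofic integral classes. A group is \emph{centrally sofic} if all its central extensions by finite cyclic groups are sofic.
\end{definition}

If $\pi_1(X)$ is centrally sofic, then every real class vanishing on $\pi_2(X)$ is sofic for the universal cover. This is the case, for instance, if $\pi_1(X)$ is residually finite and good in the sense of Serre (Lemma~\ref{lemma:examples}).

Our first result is of Akizuki--Nakano type.

\begin{theorem}[=Theorem \ref{MainThm1'}]\label{MainThm1}
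Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $\widetilde X\to X$ be a $\Gamma$-cover for which some K\"ahler class is sofic. Then
$$\cH^{p,q}(\widetilde X)=0\quad\text{for } p+q\neq n.$$
Consequently $(-1)^{n-p}\chi(X,\Omega_X^p)\geq0$ for every $p$, and $(-1)^n\chi_{\rm top}(X)\geq0$.
\end{theorem}

\begin{corollary}[=Corollary \ref{MainCor'}]\label{MainCor}
Conjecture~\ref{Singer} holds for every aspherical compact K\"ahler manifold with centrally sofic fundamental group.
\end{corollary}

Our second result is the counterpart of Theorem~\ref{MQZ}. Here $h^p_{(2)}$ denotes the von Neumann dimension of the $L^2$ cohomology of a coherent sheaf. No relation between the class $\alpha$ and the curvature of $L$ is assumed, and $L$ may be trivial.

\begin{theorem}[=Theorem \ref{MainThm2'}]\label{MainThm2}
Let $\pi:X\to Y$ be a surjective holomorphic map of connected compact K\"ahler manifolds, with $\dim Y=m$. Let $\widetilde Y\to Y$ be a $\Gamma$-cover and $\alpha\in H^{1,1}(Y,\RR)$ a pseudo-effective sofic class. Let $L$ be a line bundle on $X$ with the metric $h=(\sum_j|s_j|^2)^{-1/r}$ defined by finitely many non-zero sections of $L^{\otimes r}$, $r\geq1$. Then
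$$h^p_{(2)}(\widetilde Y,R^q\pi_*(K_X\otimes L\otimes\cI(h)))=0\quad\text{for } p\geq m-\nd(\alpha)+1,\ q\geq0.$$
In particular, if $\alpha$ is big, then $\chi(Y,R^q\pi_*(K_X\otimes L\otimes\cI(h)))\geq0$.
\end{theorem}

When $\Gamma$ is free abelian, $\pi$ is the identity and $L$ is trivial, this gives back Theorem~\ref{GL}.

On finite covers the method is effective, allows singularities, and needs no assumption on the group. Recall that a variety is an \emph{\'etale $K(\pi,1)$} if every cohomology class of positive degree with finite locally constant coefficients vanishes on some finite \'etale cover.

\begin{theorem}[=Theorem \ref{MainThm3'}]\label{MainThm3}
Let $X$ be a complex projective variety, $A$ an ample line bundle and $\cP$ a perverse sheaf of $\QQ$-vector spaces on $X$. There is a constant $C$ with the following property. If $f:X'\to X$ is a finite \'etale cover and $f^*c_1(A)$ is divisible by $N\geq2$ in $H^2(X',\ZZ)$, then
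$$\dim H^j(X',f^*\cP)\leq C\,\frac{\deg f}{\log N}\quad\text{for } j\neq0.$$
In particular, if $X$ is an \'etale $K(\pi,1)$, then $\chi(X,\cP)\geq0$. If moreover $X$ is smooth of dimension $n$, then $(-1)^n\chi_{\rm top}(X)\geq0$.
\end{theorem}

For abelian varieties, $\chi(X,\cP)\geq0$ is a theorem of Franecki and Kapranov \cite{FK00}. For its conjectural extension to aspherical varieties, see \cite{LMW21,DW24a}.

We state plainly what is not proved. We cannot remove the soficity hypothesis from Corollary~\ref{MainCor}, and we do not know whether residual finiteness of $\pi_1(X)$ alone suffices. Theorem~\ref{MainThm2} does not treat arbitrary singular metrics $h$. Nor does it settle Koll\'ar's conjecture, since a generically large fundamental group is not known to provide a big class.

All the proofs rest on one topological fact, Theorem~\ref{thm:cup}: multiplication by a sofic class is zero on reduced $L^2$ cohomology. We model the cochain complex of the cover by finite integer matrices for which the class is divisible by $N$, up to an error of small rank. If multiplication by the class has rank $s$, then a certain non-zero minor is divisible by roughly $N^s$. Hadamard's inequality bounds this minor independently of $N$, so $s$ is negligible. The hard Lefschetz theorem then gives Theorem~\ref{MainThm1}, and a mass concentration argument gives Theorem~\ref{MainThm2}.

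The closest earlier idea that we know is due to Bhatt, Schnell and Scholze \cite{BSS18}. They derive generic vanishing on abelian varieties from the hard Lefschetz theorem and the divisibility of the polarization in a tower of isogenies. The use of integrality in finite models goes back to L\"uck \cite{Luc94} and Elek--Szab\'o \cite{ES05}, and congruences are used in a related way by Boschheidgen and Jaikin-Zapirain \cite{BJ22}. In Section~\ref{Sec:KV} we adapt the proof of Bogomolov's vanishing theorem by Mourougane and Boucksom (see \cite{Mou98,Wu20}), and we use the representatives for higher direct images due to Qing and Zhou, as in \cite[\S2.3]{MQZ26}. The single inequality $\chi(X,K_X)\geq0$ for an aspherical K\"ahler manifold needs no hypothesis on the group. It follows from Gromov's twisting argument (see \cite{Gro91,Eys00}), which however gives neither the vanishing nor the sign of $\chi_{\rm top}$.

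Section~\ref{Sec:Pre} collects what we need about $L^2$ cohomology, sofic groups, numerical dimension and direct images. Theorem~\ref{MainThm1} and Corollary~\ref{MainCor} are proved in Section~\ref{Sec:AN}, Theorem~\ref{MainThm2} in Section~\ref{Sec:KV}, and Theorem~\ref{MainThm3} in Section~\ref{Sec:Singular}.

\section{Preliminaries}\label{Sec:Pre}

We write $\dim_\Gamma$ for the von Neumann dimension, and $\rk_\Gamma A$ for the von Neumann dimension of the closure of the image of a $\Gamma$-equivariant operator $A$. The rank--nullity formula holds for these, and a Hilbert $\Gamma$-module of dimension zero is zero \cite[Chapter 1]{Luc02}. We use the same letter for a form and its lift to a cover.

\subsection{$L^2$-forms and $L^2$-cochains}

Let $\widetilde X\to X$ be a $\Gamma$-cover of a compact Riemannian manifold, and let $\cV=\widetilde X\times_\Gamma\ell^2(\Gamma)$ be the associated flat Hilbert bundle. Smooth $\cV$-valued forms on $X$ are the forms on $\widetilde X$ whose covariant derivatives of all orders are square integrable. They include the $L^2$ harmonic forms. We denote by $\mathbf H$ the orthogonal projection onto $\cH^\bullet(\widetilde X)$.

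If $(X,\omega)$ is K\"ahler of dimension $n$, then $\cH^k=\bigoplus_{p+q=k}\cH^{p,q}$, and exterior multiplication by $\omega$ preserves harmonic forms. The elements of $\cH^{p,0}$ are holomorphic and closed, and
\begin{equation}\label{eq:Lefschetz}
\cH^{n,j}(\widetilde X)=\omega^j\wedge\cH^{n-j,0}(\widetilde X);
\end{equation}
see \cite[\S1]{Gro91}. Atiyah's index theorem \cite{Ati76} gives
\begin{equation}\label{eq:Atiyah}
\chi(X,\Omega^p_X)=\sum_q(-1)^q\dim_\Gamma\cH^{p,q}(\widetilde X).
\end{equation}

Fix a smooth triangulation $K$ of $X$ and order its vertices. Simplices are written $(x_0,\dots,x_k)$ with $x_0<\dots<x_k$. The cover is described by elements $g_{xy}\in\Gamma$, one for each edge, with $g_{xy}g_{yz}=g_{xz}$ on each triangle. The pull-back of the class of a group $2$-cocycle $e$ is represented by $(x,y,z)\mapsto e(g_{xy},g_{yz})$.

Let $W$ be a set equipped with a permutation $v\mapsto vg$ for each $g\in\Gamma$; we do not ask that this be an action. Let $C^k(W)$ be the space of square summable functions $f(v;x_0,\dots,x_k)$ of a point of $W$ and a $k$-simplex. For an integral $2$-cocycle $w$ on $K$, define
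\begin{align}
(d_kf)(v;x_0,\dots,x_{k+1})&=f(vg_{x_0x_1};x_1,\dots,x_{k+1})\label{eq:d}\\
&\qquad+\sum_{j=1}^{k+1}(-1)^jf(v;x_0,\dots,\widehat{x_j},\dots,x_{k+1}),\notag\\
(Uf)(v;x_0,\dots,x_{k+2})&=w(x_0,x_1,x_2)\,f(vg_{x_0x_2};x_2,\dots,x_{k+2}).\label{eq:U}
\end{align}
Both operators are given by matrices over $\ZZ\Gamma$, where a matrix $A=\sum_gA_g\,g$ acts by $(A^Wf)(v)=\sum_gA_gf(vg)$. For $W=\Gamma$ we omit the superscript. In that case we obtain the $\ell^2$ cochain complex of the cover and the cup product with $w$.

\begin{lemma}\label{lemma:de Rham}
Let $\theta$ be a closed $2$-form on $X$ representing the real class of $w$. If $U(\ker d_k)\subset\overline{\im d_{k+1}}$, then $\mathbf H(\theta\wedge u)=0$ for every $u\in\cH^k(\widetilde X)$.
\end{lemma}

\begin{proof}
Let $I$ denote integration over the simplices of the cover. It induces the de Rham isomorphism for the local system $\cV$, which is a map of $H^\bullet(X,\CC)$-modules. Hence $I(\theta\wedge u)-UI(u)\in\im d_{k+1}$, and so $I(\theta\wedge u)\in\overline{\im d_{k+1}}$. By Dodziuk's theorem \cite{Dod77}, $I$ also induces an isomorphism from reduced $L^2$ de Rham cohomology, which $\mathbf H$ identifies with $\cH^{k+2}(\widetilde X)$, onto $\ker d_{k+2}/\overline{\im d_{k+1}}$.
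\end{proof}

\subsection{Sofic groups}

Let $(W_i)$ be a sequence of non-empty finite sets. We say that a property holds for \emph{most} $v$ if the proportion of points of $W_i$ having it tends to $1$. A \emph{sofic approximation} of $\Gamma$ is such a sequence, together with permutations $v\mapsto vg$ of each $W_i$, such that for any fixed $g,g'\in\Gamma$:
\begin{itemize}
\item[(1)] $(vg)g'=v(gg')$ for most $v$;
\item[(2)] if $g\neq1$, then $vg\neq v$ for most $v$.
\end{itemize}
A countable group is \emph{sofic} if it has a sofic approximation. We recall the approximation theorem with its short proof.

\begin{theorem}[\cite{Luc94,ES05}]\label{thm:approximation}
For every sofic approximation $(W_i)$ of $\Gamma$ and every matrix $A$ over $\ZZ\Gamma$, we have $\rk(A^{W_i})/|W_i|\to\rk_\Gamma A$.
\end{theorem}

\begin{proof}
Let $A$ have $a$ columns. Let $\mu_i$ be the eigenvalue counting measure of $(A^{W_i})^*A^{W_i}$ divided by $|W_i|$, and let $\mu$ be the spectral measure of $A^*A$ for the von Neumann trace. These measures have mass $a$ and are supported in a fixed interval $[0,R]$ with $R\geq1$. By (1) and (2) the moments converge, so $\mu_i\to\mu$ weakly. The product of the non-zero eigenvalues of a positive semi-definite integer matrix is a positive integer. Hence $\mu_i((0,t))\leq a\log R/\log(1/t)$ for $0<t<1$, and therefore $\mu_i(\{0\})\to\mu(\{0\})$.
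\end{proof}

The next lemma says that a cocycle with sofic extension is a coboundary on most of a suitable approximation.

\begin{lemma}\label{lemma:trivialization}
Let $e:\Gamma\times\Gamma\to\ZZ/N$ be a $2$-cocycle such that $\Gamma_e$ is sofic. Then there are a sofic approximation $(W_i)$ of $\Gamma$ and functions $\eta_g:W_i\to\ZZ/N$ such that, for any fixed $g,g'\in\Gamma$,
\begin{equation}\label{eq:trivialization}
\eta_g(v)+\eta_{g'}(vg)-\eta_{gg'}(v)=e(g,g')\quad\text{for most } v.
\end{equation}
\end{lemma}

\begin{proof}
Let $z$ be the central generator of order $N$, and choose lifts $\widehat g\in\Gamma_e$ with $\widehat g\,\widehat{g'}=z^{e(g,g')}\widehat{gg'}$. Let $(V_i)$ be a sofic approximation of $\Gamma_e$. Each relation of $\Gamma_e$ holds at most points of $V_i$, and each word which is non-trivial in $\Gamma_e$ moves most points. In particular, most points lie on a cycle of length exactly $N$ of the permutation $z$. Let $W_i$ be the set of these cycles, and choose a point $b(v)$ on each cycle $v$. Since $N$ is fixed, a property of most points of $V_i$ holds at every point of most cycles.

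Fix $g$. For most $v$, the permutations $\widehat g$ and $z$ commute at every point of $v$. Then $\widehat g$ maps $v$ onto a cycle of length $N$, which we call $vg$, and we define $\eta_g(v)$ by
$$b(v)\,\widehat g=b(vg)\,z^{\eta_g(v)}.$$
The partial map $v\mapsto vg$ is injective. We extend it to a permutation of $W_i$, and we extend $\eta_g$ by zero. For most $v$ we have
$$b((vg)g')\,z^{\eta_g(v)+\eta_{g'}(vg)}=b(v)\,\widehat g\,\widehat{g'}=b(v(gg'))\,z^{\eta_{gg'}(v)+e(g,g')}.$$
This gives both (1) and \eqref{eq:trivialization}. If $g\neq1$, then the $N$ elements $\widehat gz^{-a}$ are non-trivial, which gives (2).
\end{proof}

Recall that $\Gamma$ is \emph{good} if its profinite completion has the same cohomology as $\Gamma$ with coefficients in every finite module \cite[I.2.6]{Ser97}.

\begin{lemma}\label{lemma:examples}
\begin{itemize}
\item[(1)] If $\pi_1(X)$ is centrally sofic, then every class in $H^2(X,\RR)$ which vanishes on $\pi_2(X)$ is sofic for the universal cover.
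\item[(2)] Amenable groups and residually finite good groups are centrally sofic. So is every group having a centrally sofic normal subgroup with amenable quotient.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The real classes vanishing on $\pi_2(X)$ are spanned by the integral classes vanishing on it. By Hopf's exact sequence, these come from $H^2(\pi_1(X),\ZZ)$.

(2) If $\Gamma$ is good, then $e\in H^2(\Gamma,\ZZ/N)$ comes from a class $e'$ on a finite quotient $G$, and $\Gamma_e$ embeds in $\Gamma\times G_{e'}$. So $\Gamma_e$ is residually finite if $\Gamma$ is. The other assertions hold because a group having a sofic normal subgroup with amenable quotient is sofic \cite{ES06}.
\end{proof}

\subsection{Numerical dimension}

Let $(Y,\omega_Y)$ be a connected compact K\"ahler manifold of dimension $m$. We refer to \cite{Bou02,BEGZ10} for volumes and positive products, and we denote by $T_{\rm ac}$ the absolutely continuous part of a positive current $T$. The numerical dimension will enter only through the following lemma.

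\begin{lemma}\label{lemma:currents}
Let $\alpha$ be a pseudo-effective class with $\nd(\alpha)=k$. There is $c>0$ such that, for every $\varepsilon>0$, the class $\alpha+\varepsilon\{\omega_Y\}$ contains a closed positive current $T$ with
$$T_{\rm ac}^m\geq c\,\varepsilon^{m-k}\omega_Y^m\quad\text{almost everywhere}.$$
\end{lemma}

\begin{proof}
The positive product is superadditive in each variable, so
$$\operatorname{vol}(\alpha+\varepsilon\{\omega_Y\})\geq\varepsilon^{m-k}\langle\alpha^k\rangle\cdot\{\omega_Y\}^{m-k},$$
and the last intersection number is positive. By Boucksom's singular Calabi--Yau theorem \cite{Bou02}, a big class $\beta$ contains a closed positive current $T$ with $T_{\rm ac}^m=\operatorname{vol}(\beta)\,\omega_Y^m/\int_Y\omega_Y^m$ almost everywhere.
\end{proof}

\subsection{Higher direct images on covers}

Let $\widetilde Y\to Y$ be a $\Gamma$-cover of a compact complex manifold, and let $\cO_Y(\cV)$ be the sheaf of holomorphic sections of its flat Hilbert bundle. For a coherent sheaf $\cF$, put
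$$\cF^{(2)}=\cF\otimes_{\cO_Y}\cO_Y(\cV),\qquad H^p_{(2)}(\widetilde Y,\cF)=H^p(Y,\cF^{(2)}).$$
These groups are modules over the von Neumann algebra of $\Gamma$. The function $\dim_\Gamma$ extends additively to all such modules \cite[Chapter 6]{Luc02}, and we set $h^p_{(2)}=\dim_\Gamma H^p_{(2)}$.

\begin{theorem}[\cite{CD01,Eys00}]\label{thm:coherent}
\begin{itemize}
\item[(1)] The numbers $h^p_{(2)}(\widetilde Y,\cF)$ are finite, and their alternating sum is $\chi(Y,\cF)$.
\item[(2)] If $\cF$ is locally free, then $H^p_{(2)}(\widetilde Y,\cF)$ is computed by the Dolbeault complex of smooth $\cF\otimes\cV$-valued forms. The classes of forms orthogonal to all $L^2$ harmonic forms make up a submodule of dimension zero.
\item[(3)] Let $\pi:X\to Y$ be a holomorphic map of compact manifolds, and give $X$ the induced cover. For every coherent sheaf $\mathcal G$ on $X$, the natural map $(R^q\pi_*\mathcal G)^{(2)}\to R^q\pi_*(\mathcal G^{(2)})$ is an isomorphism.
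\end{itemize}
\end{theorem}

\begin{theorem}[\cite{Tak95}]\label{thm:Takegoshi}
Let $(X,\omega_X)$ be a connected compact K\"ahler manifold of dimension $n$, and $\pi:X\to Y$ a surjective holomorphic map to a complex manifold. The map $\pi_*\Omega_X^{n-q}\to R^q\pi_*K_X$ given by $v\mapsto[\omega_X^q\wedge v]$ has an $\cO_Y$-linear right inverse $\sigma_q$. Moreover, $R^q\pi_*K_X$ is torsion-free. In particular, it vanishes for $q>0$ if $\pi$ is generically finite.
\end{theorem}

We deduce an $L^2$ version of the description of classes used in \cite[\S2.3]{MQZ26}.

\begin{lemma}\label{lemma:representatives}
In the situation of Theorem~\ref{thm:Takegoshi}, let $\widetilde X$ be the cover induced by $\widetilde Y$. There is an injective module homomorphism
$$H^p_{(2)}(\widetilde Y,R^q\pi_*K_X)\to H^{p+q}_{(2)}(\widetilde X,K_X),$$
and every class in its image has a representative
\begin{equation}\label{eq:representative}
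b=\pm\sum_{i_0,\dots,i_p}\pi^*(\rho_{i_0}\,\bar\partial\rho_{i_1}\wedge\dots\wedge\bar\partial\rho_{i_p})\wedge\omega_X^q\wedge v_{i_0\dots i_p}.
\end{equation}
Here $(\rho_i)$ is a partition of unity subordinate to a finite open cover $(Y_i)$ of $Y$, and $v_{i_0\dots i_p}$ is a $\cV$-valued holomorphic $(n-q)$-form on $\pi^{-1}(Y_{i_0}\cap\dots\cap Y_{i_p})$.
\end{lemma}

\begin{proof}
Let $\mathcal A^{n,\bullet}$ be the Dolbeault complex of sheaves of smooth $\cV$-valued forms on $X$. The maps $a\mapsto\omega_X^q\wedge\sigma_q(a)$ extend $\cO_Y(\cV)$-linearly to a morphism of complexes of sheaves on $Y$,
$$\bigoplus_q(R^q\pi_*K_X)^{(2)}[-q]\to\pi_*\mathcal A^{n,\bullet}.$$
It is a quasi-isomorphism by Theorem~\ref{thm:Takegoshi} and Theorem~\ref{thm:coherent}(3). The sheaves on the right are fine, so taking hypercohomology gives the injection. If a class is represented by a \v Cech cocycle $(a_{i_0\dots i_p})$, then the usual \v Cech--Dolbeault formula represents its image by \eqref{eq:representative}, with $v_{i_0\dots i_p}=\sigma_q(a_{i_0\dots i_p})$.
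\end{proof}

\section{Akizuki--Nakano type theorem}\label{Sec:AN}

We start with a lemma on block matrices, which will be used again in Section~\ref{Sec:Singular}.

\begin{lemma}\label{lemma:matrix}
Consider a block matrix
$$D=\begin{pmatrix}P&0\\U&Q\end{pmatrix}.$$
\begin{itemize}
\item[(1)] Let $\Phi$ be the restriction of $U$ to $\ker P$, followed by the orthogonal projection onto $(\im Q)^\perp$. If the entries are complex numbers, then
$$\rk D\geq\rk P+\rk Q+\rk\Phi.$$
The same holds for $\rk_\Gamma$ if the entries lie in $\CC\Gamma$.
\item[(2)] Suppose that $D$ is an integer matrix with $a$ rows, each of Euclidean norm at most $M$, where $M\geq1$. Suppose that
$$U=QE+E'P+Z+NB$$
for integer matrices $E,E',Z,B$ and an integer $N\geq2$. Then
$$\rk D\leq\rk P+\rk Q+\rk Z+a\,\frac{\log M}{\log N}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(1) The map $(x,y)\mapsto x$ sends $\ker D$ into $\ker\Phi$, and its kernel is $\ker Q$. Hence $\dim\ker D\leq\dim\ker Q+\dim\ker P-\rk\Phi$, which is the assertion.

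(2) Put $r_0=\rk P+\rk Q+\rk Z$. We have $D=D_0+ND_1$, where
$$D_0=\begin{pmatrix}1&0\\E'&1\end{pmatrix}\begin{pmatrix}P&0\\0&Q\end{pmatrix}\begin{pmatrix}1&0\\E&1\end{pmatrix}+\begin{pmatrix}0&0\\Z&0\end{pmatrix},\qquad D_1=\begin{pmatrix}0&0\\B&0\end{pmatrix}.$$
Thus $\rk D_0\leq r_0$. Suppose that $r=\rk D>r_0$, and let $\Delta$ be a non-zero $r\times r$ minor of $D$. Expand $\Delta$ by multilinearity in the rows. Every term containing more than $r_0$ rows of $D_0$ vanishes, so $N^{r-r_0}$ divides $\Delta$. By Hadamard's inequality,
$$N^{r-r_0}\leq|\Delta|\leq M^r\leq M^a.$$
Taking logarithms gives the assertion.
\end{proof}

Note that (2) asks for no bound on the entries of $E$ and $E'$. This is why the growth of a primitive plays no role below.

\begin{theorem}\label{thm:cup}
Let $\widetilde X\to X$ be a $\Gamma$-cover of a compact Riemannian manifold, and let $\theta$ be a closed real $2$-form on $X$ whose class is sofic. Then
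$$\mathbf H(\theta\wedge u)=0\quad\text{for every } k \text{ and every } u\in\cH^k(\widetilde X).$$
\end{theorem}

\begin{proof}
The statement is linear in $\theta$. We may therefore assume that $\theta$ represents a sofic integral class, given by an integral cocycle $w$ on the triangulation $K$. With the operators \eqref{eq:d} and \eqref{eq:U}, form the matrix over $\ZZ\Gamma$
$$D=\begin{pmatrix}d_k&0\\U&d_{k+1}\end{pmatrix}:C^k\oplus C^{k+1}\to C^{k+1}\oplus C^{k+2}.$$
Let $a$ be the number of simplices of $K$ of dimension $k+1$ or $k+2$, and put $M=(k+3+\max|w|^2)^{1/2}$. These two numbers are fixed from now on.

\textbf{Step 1: Finite models.}

Let $N$ and $e$ be as in Definition~\ref{def:sofic class}. There is a $1$-cochain $\eta^0$ on $K$ with values in $\ZZ/N$ such that
$$w(x,y,z)\equiv e(g_{xy},g_{yz})+\eta^0(y,z)-\eta^0(x,z)+\eta^0(x,y)\pmod N.$$
Take $(W_i)$ and $(\eta_g)$ from Lemma~\ref{lemma:trivialization}. For $v\in W_i$ and an edge $(x,y)$, choose an integer $\eta(v;x,y)$ lifting $\eta_{g_{xy}}(v)+\eta^0(x,y)$. Call $v$ \emph{regular} if, for every triangle $(x,y,z)$ of $K$,
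\begin{gather}
(vg_{xy})g_{yz}=vg_{xz},\label{eq:regular1}\\
\eta(vg_{xy};y,z)-\eta(v;x,z)+\eta(v;x,y)\equiv w(x,y,z)\pmod N.\label{eq:regular2}
\end{gather}
Since $K$ is finite, most $v$ are regular.

\textbf{Step 2: A homotopy modulo $N$.}

Write $W=W_i$. Define integer matrices $E_j:C^j(W)\to C^{j+1}(W)$ by
$$(E_jf)(v;x_0,\dots,x_{j+1})=\eta(v;x_0,x_1)\,f(vg_{x_0x_1};x_1,\dots,x_{j+1}).$$
Let $v$ be regular, let $s=(x_0,\dots,x_{k+2})$ be a simplex, and let $f\in C^k(W)$. Put $v_1=vg_{x_0x_1}$, $v_2=vg_{x_0x_2}$, and
$$F=f(v_2;x_2,\dots,x_{k+2}),\qquad G=\sum_{j=2}^{k+2}(-1)^jf(v_1;x_1,\dots,\widehat{x_j},\dots,x_{k+2}).$$
Using \eqref{eq:regular1}, we find
\begin{align*}
(d_{k+1}^WE_kf)(v;s)&=\bigl(\eta(v_1;x_1,x_2)-\eta(v;x_0,x_2)\bigr)F+\eta(v;x_0,x_1)\,G,\\
(E_{k+1}d_k^Wf)(v;s)&=\eta(v;x_0,x_1)\,(F-G),\\
(U^Wf)(v;s)&=w(x_0,x_1,x_2)\,F.
\end{align*}
By \eqref{eq:regular2}, the row $(v;s)$ of $U^W-d_{k+1}^WE_k-E_{k+1}d_k^W$ is divisible by $N$. Therefore
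$$U^W=d_{k+1}^WE_k+E_{k+1}d_k^W+Z+NB$$
for integer matrices $Z$ and $B$, where the non-zero rows of $Z$ belong to non-regular points. In particular $\rk Z=o(|W_i|)$ as $i\to\infty$.

\textbf{Step 3: Passing to the limit.}

The integer matrix $D^W$ has $a|W|$ rows. By \eqref{eq:d} and \eqref{eq:U}, each of them has norm at most $M$. Lemma~\ref{lemma:matrix}(2) gives
$$\rk D^{W_i}\leq\rk d_k^{W_i}+\rk d_{k+1}^{W_i}+o(|W_i|)+a|W_i|\frac{\log M}{\log N}.$$
Divide by $|W_i|$ and let $i\to\infty$. By Theorem~\ref{thm:approximation},
$$\rk_\Gamma D\leq\rk_\Gamma d_k+\rk_\Gamma d_{k+1}+a\,\frac{\log M}{\log N}.$$
The three ranks do not depend on $N$, and $N$ can be taken arbitrarily large. By Lemma~\ref{lemma:matrix}(1), the operator $\Phi:\ker d_k\to(\im d_{k+1})^\perp$ has von Neumann rank zero, hence is zero. This means that $U(\ker d_k)\subset\overline{\im d_{k+1}}$, and Lemma~\ref{lemma:de Rham} concludes the proof.
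\end{proof}

\begin{theorem}[=Theorem \ref{MainThm1}]\label{MainThm1'}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $\widetilde X\to X$ be a $\Gamma$-cover for which some K\"ahler class is sofic. Then
$$\cH^{p,q}(\widetilde X)=0\quad\text{for } p+q\neq n.$$
Consequently $(-1)^{n-p}\chi(X,\Omega_X^p)\geq0$ for every $p$, and $(-1)^n\chi_{\rm top}(X)\geq0$.
\end{theorem}

\begin{proof}
Reduced $L^2$ cohomology does not depend on the metric on $X$, so we may work with a K\"ahler form $\omega$ whose class is sofic. Let $u\in\cH^k(\widetilde X)$ with $k<n$. The form $\omega\wedge u$ is harmonic, so $\omega\wedge u=\mathbf H(\omega\wedge u)=0$ by Theorem~\ref{thm:cup}. Multiplication by $\omega$ is pointwise injective in degrees less than $n$, and thus $u=0$. The Hodge star operator gives the same conclusion for $k>n$.

Now \eqref{eq:Atiyah} reads $(-1)^{n-p}\chi(X,\Omega_X^p)=\dim_\Gamma\cH^{p,n-p}(\widetilde X)\geq0$. The sum of these numbers over $p$ is $(-1)^n\chi_{\rm top}(X)$.
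\end{proof}

\begin{corollary}[=Corollary \ref{MainCor}]\label{MainCor'}
Conjecture~\ref{Singer} holds for every aspherical compact K\"ahler manifold with centrally sofic fundamental group.
\end{corollary}

\begin{proof}
Since $\pi_2(X)=0$, every K\"ahler class is sofic for the universal cover by Lemma~\ref{lemma:examples}(1).
\end{proof}

\begin{remark}\label{rem:Kuga}
A sofic class may be far from satisfying the hypothesis of Theorem~\ref{Gromov}. Let $X$ be an abelian scheme over a compact curve $B$ of genus at least $2$. Suppose that the monodromy group contains an element $\gamma$ with an eigenvalue off the unit circle, as happens for Kuga's families over compact Shimura curves. Then $X$ is aspherical, and $\pi_1(X)=\ZZ^{2g}\rtimes\pi_1(B)$ is residually finite and good. So Theorem~\ref{MainThm1'} applies to $X$, and to every compact manifold with a finite holomorphic map to $X$. On the other hand, for $x,y\in\ZZ^{2g}$ the commutator of $\gamma^jx$ and $\gamma^{-j}y$ is represented by a contractible loop of length $O(j)$. It bounds a disc of symplectic area $\omega(\gamma^{2j}x,y)$, which grows exponentially along a subsequence for suitable $x$ and $y$. By Stokes' formula, no K\"ahler form on $X$ has a primitive of polynomial growth on the universal cover.
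\end{remark}

\begin{remark}
The two kinds of hypotheses can be combined. Suppose that $\theta=d\xi$ on a connected cover, where $\xi$ has at most linear growth. Let $\chi_R$ be a cut-off function equal to $1$ on the ball of radius $R$, supported in the ball of radius $2R$, with $|d\chi_R|\leq C/R$. Then $d(\chi_R\,\xi\wedge u)\to\theta\wedge u$ in $L^2$ for every $L^2$ harmonic form $u$; this is the argument of \cite{CX01,JZ00}. So Theorem~\ref{thm:cup} holds for the sum of a sofic class and a class of this kind, and so does Theorem~\ref{MainThm1'}.
\end{remark}

\section{Kawamata--Viehweg type theorem}\label{Sec:KV}

For a pseudo-effective class there is no hard Lefschetz theorem. We use instead the positivity of the form $u\wedge\bar u$ attached to a holomorphic form $u$.

\begin{lemma}\label{lemma:forms}
Let $\pi:(X,\omega_X)\to(Y,\omega_Y)$ be a surjective holomorphic map of connected compact K\"ahler manifolds of dimensions $n$ and $m$. Let $\widetilde Y\to Y$ be a $\Gamma$-cover, $\widetilde X$ the induced cover, and $\alpha$ a pseudo-effective sofic class on $Y$. Let $u\in\cH^{l,0}(\widetilde X)$. Then
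$$\pi^*\beta\wedge u=0$$
for every $(p,0)$-form $\beta$ on $Y$ with $p\geq m-\nd(\alpha)+1$.
\end{lemma}

\begin{proof}
Put $k=\nd(\alpha)$. The statement is trivial if $k=0$ or $l=n$, so assume that $k\geq1$ and $l<n$.

\textbf{Step 1: A closed positive form orthogonal to $\alpha$.}

Let $\Omega$ be the sum of $\image^{l^2}u\wedge\bar u\wedge\omega_X^{n-l-1}$ over the fibres of $\widetilde X\to X$. Since $u$ is a smooth closed form with values in the flat Hilbert bundle $\cV$, this is a smooth closed positive $(n-1,n-1)$-form on $X$. Let $\theta$ be a smooth representative of $\alpha$. The class $\pi^*\alpha$ is sofic for $\widetilde X$, so $\pi^*\theta\wedge u$ is orthogonal to all harmonic forms by Theorem~\ref{thm:cup}. As the Hodge star of $u\wedge\omega_X^{n-l-1}$ is harmonic, we get
\begin{equation}\label{eq:orthogonal}
\int_X\pi^*\theta\wedge\Omega=\image^{l^2}\int_{\widetilde X}\pi^*\theta\wedge u\wedge\bar u\wedge\omega_X^{n-l-1}=0.
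\end{equation}

\textbf{Step 2: Mass concentration.}

Let $\varepsilon_j=2^{-j}$, and let $T_j\in\alpha+\varepsilon_j\{\omega_Y\}$ be given by Lemma~\ref{lemma:currents}. Denote by $\lambda_{1,j}\leq\dots\leq\lambda_{m,j}$ the eigenvalues of $T_{j,\rm ac}$ with respect to $\omega_Y$. Let $X^\circ$ be the Zariski open set on which $\pi$ is a submersion. The closed positive current $\pi^*T_j$ dominates $\pi^*T_{j,\rm ac}$ on $X^\circ$. Hence \eqref{eq:orthogonal} gives
$$\int_{X^\circ}\pi^*T_{j,\rm ac}\wedge\Omega\leq\int_X\pi^*(\theta+\varepsilon_j\omega_Y)\wedge\Omega\leq C\varepsilon_j.$$
The masses of the $T_j$ are bounded, so we also have $\int_Y\lambda_{m,j}\,\omega_Y^m\leq C$. Divide the first inequality by $j^2\varepsilon_j$ and the second by $j^2$, and sum over $j$. It follows that for almost every $x\in X^\circ$ there is a constant $C_x$ such that, for all $j$,
\begin{equation}\label{eq:pointwise}
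\pi^*T_{j,\rm ac}\wedge\Omega\leq C_xj^2\varepsilon_j\,\omega_X^n\ \text{ at } x,\qquad\lambda_{m,j}(\pi(x))\leq C_xj^2.
\end{equation}
We may also assume that the inequality of Lemma~\ref{lemma:currents} holds at $y=\pi(x)$ for all $j$. Put $t=m-k+1$. At $y$ we have $\lambda_{t,j}^t\lambda_{m,j}^{k-1}\geq c\,\varepsilon_j^{t-1}$, and so
$$\Bigl(\frac{\lambda_{t,j}}{\varepsilon_j}\Bigr)^t\geq\frac{c\,2^j}{(C_xj^2)^{k-1}}.$$
In particular,
\begin{equation}\label{eq:large}
j^2\varepsilon_j/\lambda_{t,j}(y)\to0\quad\text{as } j\to\infty.
\end{equation}

\textbf{Step 3: Divisibility of $u$.}

Fix such a point $x$ and a point $\widetilde x\in\widetilde X$ above it. Write $T_{j,\rm ac}(y)=\sum_a\lambda_{a,j}\,\image\,\xi_{a,j}\wedge\bar\xi_{a,j}$ in an orthonormal coframe. For every $(1,0)$-covector $\zeta$ at $\widetilde x$ we have
$$\image\,\zeta\wedge\bar\zeta\wedge\image^{l^2}u\wedge\bar u\wedge\omega_X^{n-l-1}=c_{n,l}\,|\zeta\wedge u|^2\,\omega_X^n,$$
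where $c_{n,l}>0$ depends only on $n$ and $l$. By \eqref{eq:pointwise} and \eqref{eq:large}, it follows that $\pi^*\xi_{a,j}\wedge u(\widetilde x)\to0$ for $t\leq a\leq m$. Passing to a subsequence, we obtain $k$ orthonormal covectors $\xi_t,\dots,\xi_m$ at $y$ with $\pi^*\xi_a\wedge u(\widetilde x)=0$.

Their pull-backs are linearly independent, because $x\in X^\circ$. So $u(\widetilde x)$ is divisible by $\pi^*(\xi_t\wedge\dots\wedge\xi_m)$. Since $p+k>m$, we have $\beta\wedge\xi_t\wedge\dots\wedge\xi_m=0$, and hence $\pi^*\beta\wedge u=0$ at $\widetilde x$. This holds at almost every point, and so at every point by continuity.
\end{proof}

\begin{theorem}[=Theorem \ref{MainThm2}]\label{MainThm2'}
Let $\pi:X\to Y$ be a surjective holomorphic map of connected compact K\"ahler manifolds, with $\dim Y=m$. Let $\widetilde Y\to Y$ be a $\Gamma$-cover and $\alpha\in H^{1,1}(Y,\RR)$ a pseudo-effective sofic class. Let $L$ be a line bundle on $X$ with the metric $h=(\sum_j|s_j|^2)^{-1/r}$ defined by finitely many non-zero sections of $L^{\otimes r}$, $r\geq1$. Then
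$$h^p_{(2)}(\widetilde Y,R^q\pi_*(K_X\otimes L\otimes\cI(h)))=0\quad\text{for } p\geq m-\nd(\alpha)+1,\ q\geq0.$$
In particular, if $\alpha$ is big, then $\chi(Y,R^q\pi_*(K_X\otimes L\otimes\cI(h)))\geq0$.
\end{theorem}

\begin{proof}
\textbf{Step 1: Reduction to the trivial bundle.}

Let $\mu:X_1\to X$ be a projective log resolution of the linear system spanned by the $s_j$. Its pull-back is the sum of a free linear system and a fixed divisor $F$. Take two general members $D_1,D_2$ of the free part; they may be empty. Then $D=D_1+D_2+2F$ belongs to $|\mu^*L^{\otimes2r}|$, has simple normal crossing support, and satisfies $\lfloor D/2r\rfloor=\lfloor F/r\rfloor$. Hence the line bundle
$$\mathcal M=K_{X_1}\otimes\mu^*L\otimes\cO_{X_1}(-\lfloor D/2r\rfloor)$$
satisfies $\mu_*\mathcal M=K_X\otimes L\otimes\cI(h)$.

Let $\tau:X'\to X_1$ be a projective resolution of the cyclic cover of degree $2r$ defined by $D$. The manifold $X'$ is compact K\"ahler, and each of its components surjects onto $X$. The sheaf $\mathcal M$ is a direct summand of $\tau_*K_{X'}$ by \cite[\S3]{EV92}. Moreover $R^j(\mu\tau)_*K_{X'}=0$ for $j>0$ by Theorem~\ref{thm:Takegoshi}. So $R^q\pi_*(K_X\otimes L\otimes\cI(h))$ is a direct summand of $R^q(\pi\mu\tau)_*K_{X'}$. Replacing $X$ by the components of $X'$, we are reduced to the sheaves $R^q\pi_*K_X$.

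\textbf{Step 2: The representatives have no harmonic part.}

Let $n=\dim X$ and $p\geq m-\nd(\alpha)+1$. By Lemma~\ref{lemma:representatives}, we may regard $H^p_{(2)}(\widetilde Y,R^q\pi_*K_X)$ as a submodule of $H^{p+q}_{(2)}(\widetilde X,K_X)$, so we may assume that $p+q\leq n$. Each of its elements has a representative $b$ of the form \eqref{eq:representative}.

By \eqref{eq:Lefschetz}, a harmonic $(n,p+q)$-form can be written $\omega_X^{p+q}\wedge u$ with $u\in\cH^{n-p-q,0}(\widetilde X)$. The inner product of $b$ with this form is a constant multiple of $\int_{\widetilde X}b\wedge\bar u$. Apply Lemma~\ref{lemma:forms} to $\beta=\partial\rho_{i_1}\wedge\dots\wedge\partial\rho_{i_p}$ and take complex conjugates. We obtain
$$\pi^*(\bar\partial\rho_{i_1}\wedge\dots\wedge\bar\partial\rho_{i_p})\wedge\bar u=0,$$
and so $b\wedge\bar u=0$ identically. Thus $b$ is orthogonal to all harmonic forms, and our submodule has dimension zero by Theorem~\ref{thm:coherent}(2).

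If $\alpha$ is big, then $\nd(\alpha)=m$. The Euler characteristic is then equal to $h^0_{(2)}$ by Theorem~\ref{thm:coherent}(1), and is therefore non-negative.
\end{proof}

\section{Singular case}\label{Sec:Singular}

In this section we work on finite covers, where the homotopy of Section~\ref{Sec:AN} has no error term. We use the hard Lefschetz theorem of Sabbah and Mochizuki \cite{Sab05,Moc07}: if $\cP$ is a semisimple complex perverse sheaf on a projective variety $X$ and $A$ is ample, then
$$c_1(A)^j:H^{-j}(X,\cP)\to H^j(X,\cP)$$
is an isomorphism for every $j\geq0$.

\begin{theorem}[=Theorem \ref{MainThm3}]\label{MainThm3'}
Let $X$ be a complex projective variety, $A$ an ample line bundle and $\cP$ a perverse sheaf of $\QQ$-vector spaces on $X$. There is a constant $C$ with the following property. If $f:X'\to X$ is a finite \'etale cover and $f^*c_1(A)$ is divisible by $N\geq2$ in $H^2(X',\ZZ)$, then
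$$\dim H^j(X',f^*\cP)\leq C\,\frac{\deg f}{\log N}\quad\text{for } j\neq0.$$
In particular, if $X$ is an \'etale $K(\pi,1)$, then $\chi(X,\cP)\geq0$. If moreover $X$ is smooth of dimension $n$, then $(-1)^n\chi_{\rm top}(X)\geq0$.
\end{theorem}

\begin{proof}
Perverse sheaves have finite length, and $\dim H^j$ is subadditive in short exact sequences. So for the inequality we may assume that $\cP$ is simple. Then $f^*\cP\otimes\CC$ is semisimple, because an irreducible rational local system remains semisimple after complexification and after pull-back to a finite cover.

\textbf{Step 1: An integral model.}

Choose a triangulation $K$ of $X$ adapted to $\cP$, and order its vertices. By \cite[\S8.1]{KS90}, $\cP$ is represented by a bounded complex $\cF^\bullet$ of sheaves which are constant of finite rank on the open simplices. Such a complex consists of $\QQ$-vector spaces $\cF^i(s)$, with maps $\cF^i(s)\to\cF^i(s')$ for $s\subset s'$ and differentials $\cF^i(s)\to\cF^{i+1}(s)$. By induction on $i+\dim s$, choose lattices $\Lambda^i(s)\subset\cF^i(s)$ preserved by all these maps, and fix a basis of each. Fix also an integral cocycle $w$ on $K$ representing $c_1(A)$.

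Lift all these data to the triangulation $K'$ of $X'$. The \v Cech complex of the covering by open stars,
$$C^j=\bigoplus_{s\in K',\ i+\dim s=j}\Lambda^i(f(s)),$$
computes $H^\bullet(X',f^*\cP)$ after tensoring with $\QQ$. Under the cup product it is a differential graded module over the integral cochains of $K'$. Let $d_j$ be its differential, let $U$ be the cup product with $f^*w$, and put
$$D=\begin{pmatrix}d_j&0\\U&d_{j+1}\end{pmatrix}.$$
Each row of $D$ has the same non-zero entries as a row of the corresponding matrix for $K$. So the rows have norm at most $M$, and there are at most $a\deg f$ of them, where $M\geq1$ and $a$ do not depend on $f$ or $j$.

\textbf{Step 2: The rank of the Lefschetz operator.}

By assumption $f^*w=\delta\eta+N\sigma$ for integral cochains $\eta$ and $\sigma$ on $K'$. Let $E$ and $B$ be the cup products with $\eta$ and $\sigma$. The Leibniz rule gives $U=d_{j+1}E+Ed_j+NB$. The map $\Phi$ of Lemma~\ref{lemma:matrix} has the same rank as
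$$f^*c_1(A):H^j(X',f^*\cP)\to H^{j+2}(X',f^*\cP).$$
By the two parts of that lemma, with $Z=0$, this rank is at most $a\deg f\cdot\log M/\log N$. The bundle $f^*A$ is ample. So by the hard Lefschetz theorem, $f^*c_1(A)$ is injective on $H^j$ for $j<0$ and maps $H^{j-2}$ onto $H^j$ for $j>0$. This proves the inequality with $C=a\log M$.

\textbf{Step 3: Euler characteristics.}

Let $\cP$ be arbitrary again, and suppose that $X$ is an \'etale $K(\pi,1)$. For every $N$, the reduction of $c_1(A)$ modulo $N$ vanishes on some finite \'etale cover $f$. This means that $f^*c_1(A)$ is divisible by $N$. Counting simplices gives $\chi(X',f^*\cP)=\deg f\cdot\chi(X,\cP)$. As $H^j(X',f^*\cP)=0$ for $|j|>\dim X$, we obtain
$$\chi(X,\cP)\geq-\frac{2C\dim X}{\log N}.$$
Letting $N\to\infty$ gives $\chi(X,\cP)\geq0$. The last assertion is the case $\cP=\QQ_X[n]$.
\end{proof}

\end{document}
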